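\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate,mathtools}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{customthm}{Theorem}
\renewcommand{\thecustomthm}{\Alph{customthm}}
\theoremstyle{remark}
\newtheorem{remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\renewcommand{\epsilon}{\varepsilon}
\DeclarePairedDelimiter{\gen}{\langle}{\rangle}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title{Squares of normal subsets and a variant on Jordan's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

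\begin{abstract}
For $G$ an arbitrary finite group and $A$ a normal subset with $\abs{A^2}\le K\abs{A}$, we prove that $G$ has a normal subgroup $N$ such that $A$ lies in $\exp(O(\log^4 2K))$ cosets of $N$ and $A^2$ contains nine tenths of a coset of $[N,N]$. This gives a Freiman theorem with quasi-polynomial bounds for normal subsets of all finite groups. We also show that the spectral gap of a normal Cayley graph of a finite perfect group is, up to an absolute constant factor, the least proportion of the connection set lying outside a proper subgroup. The proofs do not use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

A subset $A$ of a group $G$ is \emph{normal} if it is a union of conjugacy classes. We write $A^n$ for the set of products of $n$ elements of $A$ and put $A^{-n}=(A^{-1})^n$. A recurring theme in the study of products of conjugacy classes is that a restriction on $A^2$ imposes structure on $G$. Guralnick and Navarro \cite{GN} prove that, if $A=a^G$ and $A^2$ is a conjugacy class, then $A=a[G,a]$ and $[G,a]$ is soluble. Higher powers are treated in \cite{BCFM}. Parker and Saunders \cite{PS1} prove that $\gen{A}$ is soluble when $A$ consists of elements of prime order $p$ and $A^2$ consists of $p$-elements. In \cite{PS2} they raise the general question of how a normal subset expands when it is squared, expecting the expansion to be substantial away from soluble groups.

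The most basic measure of expansion is the ratio $\abs{A^2}/\abs{A}$. It equals $1$ in the situation of Guralnick and Navarro, and the square of a conjugacy class is still a coset of a normal subgroup when the ratio is less than $3/2$ (see \cite{Camina}). Our main result applies to every value of the ratio in every finite group. Logarithms are natural throughout.

\begin{customthm}\label{thm:A}
There is an absolute constant $c$ with the following property. Suppose $G$ is a finite group and $A$ is a non-empty normal subset of $G$ with $\abs{A^2}\le K\abs{A}$. Then $G$ has a normal subgroup $N$ such that
\begin{enumerate}[\rm(i)]
\item $A$ is contained in at most $\exp(c\log^4 2K)$ cosets of $N$; and
\item $A^2$ contains at least nine tenths of the el\-e\-ments of some coset of the derived subgroup $N'$.
\end{enumerate}
\end{customthm}

By (ii), $N'\subseteq A^{-2}A^2$ and $A^4$ contains a whole coset of $N'$. So a normal subset has a small square only if it nearly fills out cosets of a normal subgroup and, modulo that subgroup, lies in few cosets of an abelian normal subgroup. Nothing is assumed about $G$, and the constant $c$ is effective.

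Theorem~\ref{thm:A} is a quantitative form, for normal subsets, of the Helfgott--Lindenstrauss conjecture. Breuillard, Green and Tao \cite{BGT} proved the qualitative form of this conjecture for arbitrary subsets, with a nilpotent section in place of $N/N'$, but their proof gives no explicit bound on the number of cosets. The explicit results known to us restrict the ambient group. They depend on the nilpotency class \cite{Tointon} or on the degree of a linear group \cite{EMPS}, or they concern normal subsets of polynomial growth in monomial groups \cite{SandersMonomial}. For normal subsets of simple groups, the classification yields polynomial growth \cite{GPSS,LSS,LS}, which in that case is stronger than the bound in (i). We do not know whether the exponent $4$ can be lowered to $1$ in general.

Three corollaries follow. The first completes the description of $A$. Recall that a \emph{coset progression of rank $d$} in an abelian group is a set $F\{x_1^{n_1}\cdots x_d^{n_d}\mid \abs{n_i}\le m_i\}$ with $F$ a finite subgroup.

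\begin{Cor}\label{cor:freiman}
Let $G$, $A$, $K$ and $N$ be as in Theorem~\ref{thm:A}. Then $(A^{-1}A)^6$ contains the full preimage $P$ of a coset progression in $N/N'$ of rank $O(\log^6 2K)$ with $\abs{P}\ge \exp(-O(\log^7 2K))\abs{A}$. The implied constants are absolute.
\end{Cor}

The second gives a precise form to the expectation expressed in \cite{PS2}.

\begin{Cor}\label{cor:soluble}
Let $G$, $A$ and $K$ be as in Theorem~\ref{thm:A}. Then either $A^2$ contains at least nine tenths of a coset of a non-trivial perfect normal subgroup of $G$, or $A$ is contained in at most $\exp(c\log^4 2K)$ cosets of the soluble radical of $G$.
\end{Cor}

The third is an approximate version of the equality $A=a[G,a]$ of Guralnick and Navarro.

\begin{Cor}\label{cor:class}
Let $G$, $A$, $K$ and $N$ be as in Theorem~\ref{thm:A}, and assume that $A=a^G$ is a conjugacy class. Then $aN$ has at most $\exp(c\log^4 2K)$ conjugates in $G/N$, and $\abs{A\cap aN'}\ge \frac{9}{10}K^{-3}\abs{N'}$.
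\end{Cor}

Intervals in cyclic groups of prime order show that the abelian section in Theorem~\ref{thm:A} cannot be omitted. Normality of $A$ is also needed. In the Heisenberg group of order $p^3$, let $A$ consist of the matrices with entries $\abs{x},\abs{y}\le n$ and corner entry $\abs{z}\le n^2$, where $p$ is much larger than $n^2$. Then $\abs{A^2}/\abs{A}$ is bounded. However, $A$ meets more than $2n$ cosets of each proper normal subgroup, and $A^2$ contains only $O(n^2)$ elements of each coset of the derived subgroup.

Our second theorem concerns expansion in the spectral sense. A \emph{normal measure} on a finite group is a probability measure which is constant on conjugacy classes.

\begin{customthm}\label{thm:B}
Suppose $G$ is a finite group, $M$ is a normal subgroup of $G$ and $\mu$ is a normal measure on $G$. Assume that $\mu(G\setminus C)\ge\epsilon$ for every subgroup $C$ of $G$ which does not contain $M$. If $\chi\in\Irr(G)$ and $M'\not\le\ker\chi$, then
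$$\sum_{x\in G}\mu(x)\abs{\chi(x)}\le\Bigl(1-\frac{\epsilon}{12}\Bigr)\chi(1).$$
\end{customthm}

For a normal subset $A$, the numbers $\sum_{a\in A}\chi(a)/(\abs{A}\chi(1))$ with $\chi\in\Irr(G)$ are the normalized eigenvalues of the Cayley graph defined by $A$. For groups of Lie type and symmetric groups they have been estimated using the character theory of those groups (see, for example, \cite{Gluck,PP}). Theorem~\ref{thm:B} shows that, in any finite perfect group, the obvious obstruction to expansion is the only one.

\begin{Cor}\label{cor:gap}
Suppose $G$ is a non-trivial finite perfect group and $A$ is a non-empty normal subset of $G$. Set
$$\epsilon=\min_{C<G}\frac{\abs{A\setminus C}}{\abs{A}}\quad\text{and}\quad \lambda=\max_{1\ne\chi\in\Irr(G)}\frac{\abs{\sum_{a\in A}\chi(a)}}{\abs{A}\chi(1)}.$$
Then $\epsilon/12\le 1-\lambda\le 2\epsilon$.
\end{Cor}

\begin{Cor}\label{cor:generators}
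Suppose $G$ is a finite group, $A$ is a normal subset of $G$, and $M=\gen{A}\ne1$ is generated by $r$ elements of $A$.
\begin{enumerate}[\rm(i)]
\item If $A=a^G$, $\chi\in\Irr(G)$ and $M'\not\le\ker\chi$, then $\abs{\chi(a)}\le(1-\frac1{12r})\chi(1)$.
\item If $n\ge12r\log\abs{M}$, then $A^n$ contains a coset of $M'$.
\end{enumerate}
\end{Cor}

We can always take $r\le\log_2\abs{M}$. Hence, if $G$ is perfect and generated by the normal subset $A$, then $A^n=G$ for all $n\ge18\log^2\abs{G}$. For simple groups, Liebeck and Shalev \cite{LS} obtain the sharper bound $O(\log\abs{G}/\log\abs{A})$ from the classification. We know of no earlier polylogarithmic bound which avoids it.

Part (i) of Corollary~\ref{cor:generators} is best possible apart from the constant $12$. For a transposition in $\Sym(n)$ we have $r=n-1$, and the standard character has ratio $1-2/(n-1)$. Rotations in large dihedral groups show that the condition on $M'$ is needed.

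The remaining sections are arranged as follows. Section~\ref{sec:prelim} collects general lemmas. For a probability measure $\mu$ on a finite group $G$, define
$$N(\mu)=\bigcap\{C\le G\mid\mu(C)\ge 9/10\}.$$
This subgroup is normal if $\mu$ is normal. Section~\ref{sec:jordan} proves the following result, on which both main theorems rest.

\begin{Thm}\label{thm:main}
Suppose $\mu$ is a normal measure on a finite group $G$ and $\chi\in\Irr(G)$. If $N(\mu)'\not\le\ker\chi$, then $\sum_{x\in G}\mu(x)\abs{\chi(x)}\le\frac{89}{90}\chi(1)$.
\end{Thm}

As in the proofs of Jordan's Theorem by Bieberbach, Frobenius and Schur (see \cite[\S36]{CR}), we examine the commutators of an element which is as close to the identity as possible. We must use the normalized trace norm, in which an individual commutator need not shrink. The new observation is that commutators do shrink on average over a conjugacy class.

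In Section~\ref{sec:entropy} we show that $N(\mu)$ is large when $\mu$ is uniform on a symmetric set with a small square. This plays the role of Chang's lemma \cite{Chang}. The comparison of entropies one step at a time was suggested by Gilmer's work on union-closed families \cite{Gilmer}. Section~\ref{sec:periods} adapts the almost-periodicity argument of Croot and Sisask \cite{CS}, in the form used by Sanders \cite{Sanders} for abelian groups. Section~\ref{sec:proofs} combines these results to prove the statements above.

\section{Preliminary results}\label{sec:prelim}

From now on $G$ is a finite group. For a non-empty subset $S$ of $G$, $\mu_S$ is the uniform probability measure on $S$. For functions on $G$ we set $(f*f')(x)=\sum_{yz=x}f(y)f'(z)$ and $\norm{f}_q=(\sum_x\abs{f(x)}^q)^{1/q}$. If $f$ is a class function and $\chi\in\Irr(G)$ is afforded by $\rho$, then Schur's Lemma gives
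$$\sum_{x\in G}f(x)\rho(x)=\widehat f(\chi)I,\quad\text{where}\quad\widehat f(\chi)=\frac1{\chi(1)}\sum_{x\in G}f(x)\chi(x).$$
Thus convolution of class functions corresponds to multiplication of their transforms. Moreover, $\norm{f}_2^2=\abs{G}^{-1}\sum_\chi\chi(1)^2\abs{\widehat f(\chi)}^2$.

\begin{Lem}\label{lem:smoothing}
Suppose $H$ is a normal subgroup of $G$, and $\nu$ and $\sigma$ are normal measures. If $\abs{\widehat\sigma(\chi)}\le\theta$ for all $\chi\in\Irr(G)$ with $H\not\le\ker\chi$, then $\norm{\nu*\sigma-\nu*\sigma*\mu_H}_2\le\theta\norm{\nu}_2$.
\end{Lem}

\begin{proof}
We have $\widehat{\mu_H}(\chi)=1$ if $H\le\ker\chi$, and $\widehat{\mu_H}(\chi)=0$ otherwise. Now apply the formula for $\norm{f}_2^2$.
\end{proof}

The Pl\"unnecke--Ruzsa inequalities hold for normal subsets, because $AB=BA$ whenever $A$ is normal.

\begin{Lem}\label{lem:plunnecke}
Suppose $A$ is a non-empty normal subset with $\abs{A^2}\le K\abs{A}$. Then $\abs{A^{-i}A^j}\le K^{i+j}\abs{A}$ for all $i,j\ge0$.
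\end{Lem}

\begin{proof}
By Petridis's theorem \cite{Petridis}, there is a non-empty $X\subseteq A$ such that $\abs{BXA}\le K\abs{BX}$ for all $B\subseteq G$. Hence
$$\abs{XA^n}=\abs{A^{n-1}XA}\le K\abs{A^{n-1}X}=K\abs{XA^{n-1}},$$
and so $\abs{XA^n}\le K^n\abs{X}$. Ruzsa's triangle inequality $\abs{X}\abs{U^{-1}V}\le\abs{XU}\abs{XV}$, with $U=A^i$ and $V=A^j$, gives the result.
\end{proof}

For a normal subgroup $N$, we write $\abs{AN/N}$ for the number of cosets of $N$ which meet $A$.

\begin{Lem}\label{lem:cosets}
If $N$ is a normal subgroup of $G$, $A\subseteq G$, and $B$ is contained in a coset of $N$, then $\abs{AN/N}\abs{B}\le\abs{AB}$.
\end{Lem}

\begin{proof}
If $a$ and $a'$ lie in different cosets of $N$, then $aB$ and $a'B$ are disjoint.
\end{proof}

Let $h(t)=-t\log t-(1-t)\log(1-t)$ be the binary entropy function.

\begin{Lem}\label{lem:binary}
For $x,y\in[0,1]$ we have $h(xy)\le xh(y)+yh(x)$.
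\end{Lem}

\begin{proof}
We may assume that $xy\ne0$. For $0<t\le1$, expanding $\log(1-t)$ gives
$$\frac{h(t)}t=-\log t+\sum_{n\ge1}\frac{1-t^n}{n(n+1)}.$$
Since $1-x^ny^n\le(1-x^n)+(1-y^n)$, it follows that $h(xy)/(xy)\le h(x)/x+h(y)/y$.
\end{proof}

The last result of this section is a special case of \cite[Theorem 1.1]{Sanders}. It is used only for Corollary~\ref{cor:freiman}.

\begin{Thm}[Sanders]\label{thm:sanders}
Suppose $B$ is a non-empty finite subset of an abelian group and $\abs{B^2}\le L\abs{B}$. Then $B^2B^{-2}$ contains a coset progression of rank $O(\log^6 2L)$ and size at least $\exp(-O(\log^7 2L))\abs{B}$.
\end{Thm}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:jordan}

Let $\mu$ be a normal measure on $G$ and $\chi\in\Irr(G)$. If $\overline\mu$ is the image of $\mu$ on $G/\ker\chi$, then the image of $N(\mu)$ is contained in $N(\overline\mu)$. We may therefore assume throughout this section that $\chi$ is faithful.

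Let $\rho$ be a unitary representation affording $\chi$. For a matrix $X$ of size $\chi(1)$, set $\norm{X}^2=\tr(X^*X)/\chi(1)$. This norm is unchanged when $X$ is multiplied on either side by a unitary matrix. Choose a class function $\omega$ with $\abs{\omega(x)}=1$ and $\chi(x)=\omega(x)\abs{\chi(x)}$ for all $x\in G$. Put
$$\theta=\frac1{\chi(1)}\sum_{x\in G}\mu(x)\abs{\chi(x)},\qquad\delta=2-2\theta,\qquad D(x)=\rho(x)-\omega(x)I.$$

\begin{Lem}\label{lem:average}
For every matrix $X$ of size $\chi(1)$,
$$\sum_{x\in G}\mu(x)\norm{D(x)X}^2=\sum_{x\in G}\mu(x)\norm{XD(x)}^2=\delta\norm{X}^2.$$
\end{Lem}

\begin{proof}
We have
\begin{equation}\label{eq:DD}
D(x)^*D(x)=D(x)D(x)^*=2I-\overline{\omega(x)}\rho(x)-\omega(x)\rho(x)^*.
\end{equation}
As $\mu\overline\omega$ is a class function, $\sum_x\mu(x)\overline{\omega(x)}\rho(x)=\theta I$. So the $\mu$-average of the matrix in \eqref{eq:DD} is $\delta I$. The claim follows because $\chi(1)\norm{D(x)X}^2=\tr(X^*D(x)^*D(x)X)$ and $\chi(1)\norm{XD(x)}^2=\tr(XD(x)D(x)^*X^*)$.
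\end{proof}

For $g\in G$, define $\ell(g)=\norm{\rho(g)-I}$. This is positive when $g\ne1$. We write $[g,x]=g^{-1}x^{-1}gx$.

\begin{Lem}\label{lem:shrink}
If $1\ne g\in G$, then $\mu(\{x\in G\mid\ell([g,x])\ge\ell(g)\})\le4\delta$.
\end{Lem}

\begin{proof}
Set $X=\rho(g)-I$. Then
$$\ell([g,x])=\norm{\rho(g)\rho(x)-\rho(x)\rho(g)}=\norm{XD(x)-D(x)X},$$
so $\ell([g,x])^2\le2\norm{XD(x)}^2+2\norm{D(x)X}^2$. By Lemma~\ref{lem:average}, the $\mu$-average of $\ell([g,x])^2$ is at most $4\delta\ell(g)^2$. Now apply Markov's inequality.
\end{proof}

\begin{Lem}\label{lem:heisenberg}
Suppose $Z$ is an abelian normal subgroup of $G$ and $g\in C_G(Z)$. Let $\zeta\in\Irr(Z)$ be a constituent of $\chi_Z$, and let $e_\zeta$ be the orthogonal projection onto the $\zeta$-eigenspace of $\rho(Z)$. Set
$$C=\{x\in G\mid[g,x]\in Z\}\quad\text{and}\quad C_\zeta=\{x\in C\mid\rho(x)\text{ commutes with }\rho(g)e_\zeta\}.$$
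Then $C$ and $C_\zeta$ are subgroups and $\mu(C\setminus C_\zeta)\le\delta/2$.
\end{Lem}

\begin{proof}
The set $C$ is the preimage of $C_{G/Z}(gZ)$, so $C$ and $C_\zeta$ are subgroups. Note that $\rho(g)$ commutes with $e_\zeta$.

Let $x\in C\setminus C_\zeta$. We claim that $\tr(\rho(x)e_\zeta)=0$. If $x$ does not fix $\zeta$, then $\rho(x)$ maps the $\zeta$-eigenspace to a different eigenspace, and the claim holds. Otherwise $\rho(x)$ commutes with $e_\zeta$, and $gx=xg[g,x]$ gives
$$\rho(g)\rho(x)e_\zeta=\zeta([g,x])\rho(x)\rho(g)e_\zeta.$$
As $x\notin C_\zeta$, we have $\zeta([g,x])\ne1$. Conjugation by $\rho(g)$ multiplies $\rho(x)e_\zeta$ by this scalar and preserves its trace. So the claim holds in this case too.

By \eqref{eq:DD}, we now have $\norm{D(x)e_\zeta}^2=2\norm{e_\zeta}^2$ for all $x\in C\setminus C_\zeta$. Lemma~\ref{lem:average} with $X=e_\zeta$ yields $2\mu(C\setminus C_\zeta)\le\delta$.
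\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $N=N(\mu)$ and $Z=Z(N)$. These are normal subgroups of $G$, and $N\ne Z$ by hypothesis. Assume that $\theta>89/90$, so that $\delta<1/45$.

Choose $g\in N\setminus Z$ with $\ell(g)$ minimal, and adopt the notation of Lemma~\ref{lem:heisenberg}. If $x\in G\setminus C$, then $[g,x]\in N\setminus Z$ and so $\ell([g,x])\ge\ell(g)$. Therefore $\mu(G\setminus C)\le4\delta$ by Lemma~\ref{lem:shrink}. For each constituent $\zeta$ of $\chi_Z$, Lemma~\ref{lem:heisenberg} now gives
$$\mu(C_\zeta)\ge1-\tfrac92\delta>\tfrac9{10},$$
and so $N\le C_\zeta$ by the definition of $N$. Hence $\rho(N)$ commutes with $\sum_\zeta\rho(g)e_\zeta=\rho(g)$. Since $\rho$ is faithful, $g\in Z$, which is a contradiction.
\end{proof}

\section{The size of $N(\mu_T)$ when $T^2$ is small}\label{sec:entropy}

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. We use the chain rule, subadditivity, and the fact that conditioning does not increase entropy. The next result does not require $T$ to be normal.

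\begin{Prop}\label{prop:chang}
Suppose $T=T^{-1}$ is a non-empty subset of $G$ with $\abs{T^2}\le L\abs{T}$. Then some left coset of $N(\mu_T)$ contains at least $L^{-9}\abs{T}$ elements of $T$.
\end{Prop}

\begin{proof}
Let $Y,X_1,X_2,X_3$ be independent uniform random elements of $T$. Put $Z_i=YX_i$ and $Z=(Z_1,Z_2,Z_3)$. Then
\begin{equation}\label{eq:information}
\Inf(Y;Z)=\Ent(Z)-\Ent(Z\mid Y)\le3\log\abs{T^2}-3\log\abs{T}\le3\log L.
\end{equation}
We shall show that $Z$ nevertheless reveals a fixed proportion of the entropy of the coset $YN$, where $N=N(\mu_T)$.

List the subgroups $C$ with $\mu_T(C)\ge9/10$ as $C_1,\dots,C_n$. Set $N_0=G$ and $N_j=N_{j-1}\cap C_j$, so that $N_n=N$. Define $\eta_j=\Ent(YN_j\mid YN_{j-1})$. The chain rule gives $\Ent(YN)=\sum_j\eta_j$. As $T=T^{-1}$, we also have $\eta_j=\Ent(N_jX_i\mid N_{j-1}X_i)$ for each $i$. We claim that
\begin{equation}\label{eq:step}
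\Ent(YN_j\mid YN_{j-1},Z)\le\tfrac{63}{100}\eta_j.
\end{equation}

Fix $j$. Let $E_i$ be the indicator of the event $X_i\notin C_j$, and let $F$ be the indicator of the event $E_1+E_2+E_3\ge2$. Then $\Prob(F=1)\le3/100$, and $F$ is independent of $Y$. If $F=0$, at least two of the three cosets $Z_iC_j$ equal $YC_j$. In that case $Z$ determines $YC_j$, and so $Z$ and $YN_{j-1}$ determine $YN_j=YN_{j-1}\cap YC_j$. Consequently
\begin{align}
\Ent(YN_j\mid YN_{j-1},Z)&\le\Ent(F\mid YN_{j-1},Z)+\Prob(F=1)\,\Ent(YN_j\mid YN_{j-1},F=1)\notag\\
&\le\Ent(F\mid YN_{j-1},Z)+\tfrac3{100}\eta_j.\label{eq:decode}
\end{align}

The right coset $W_i=N_{j-1}X_i$ equals $(YN_{j-1})^{-1}Z_i$, so it is determined by $YN_{j-1}$ and $Z$. Also $F$ is a function of the products $E_iE_k$ with $i<k$. Hence
$$\Ent(F\mid YN_{j-1},Z)\le\sum_{i<k}\Ent(E_iE_k\mid W_i,W_k)=\sum_{i<k}\Exp\,h(q_iq_k),$$
where $q_i=\Prob(E_i=1\mid W_i)$. The random variables $q_1,q_2,q_3$ are independent, and $\Exp\,q_i\le1/10$. Since $N_j\le C_j$, the coset $N_jX_i$ determines $E_i$, and therefore $\Exp\,h(q_i)=\Ent(E_i\mid W_i)\le\eta_j$. Lemma~\ref{lem:binary} now gives $\Exp\,h(q_iq_k)\le\frac2{10}\eta_j$ for $i<k$. Together with \eqref{eq:decode}, this proves \eqref{eq:step}.

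Summing \eqref{eq:step} over $j$ yields $\Ent(YN\mid Z)\le\frac{63}{100}\Ent(YN)$. By \eqref{eq:information},
$$\tfrac{37}{100}\Ent(YN)\le\Inf(YN;Z)\le\Inf(Y;Z)\le3\log L.$$
Thus $\Ent(YN)\le9\log L$, and so $YN$ takes some value with probability at least $L^{-9}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} and Proposition~\ref{prop:chang} already give a statement with polynomial bounds. Suppose $T=T^{-1}$ is a non-empty normal subset with $\abs{T^2}\le L\abs{T}$, and let $N=N(\mu_T)$. Then $T$ lies in at most $L^{10}$ cosets of $N$, by Lemma~\ref{lem:cosets}, and $\abs{\widehat{\mu_T}(\chi)}\le89/90$ whenever $N'\not\le\ker\chi$.
\end{remark}

\section{Almost periods of a normal subset}\label{sec:periods}

The argument in this section is due to Croot and Sisask \cite{CS} and Sanders \cite{Sanders}. We give it in full because we need the resulting set to be normal.

\begin{Prop}\label{prop:periods}
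Suppose $A$ is a non-empty normal subset of $G$ with $\abs{A^2}\le K\abs{A}$, and $k$ is a positive integer. Set $q=2+\log K$ and $m=\lceil(80ek)^2q\rceil$. Then there is a normal subset $T=T^{-1}\subseteq AA^{-1}$ with $\abs{T}\ge\frac12K^{-m}\abs{A}$ such that, for every $u\in T^k$,
$$\abs{\{(a,b)\in A\times A\mid aub\in A^2\}}\ge\tfrac{19}{20}\abs{A}^2.$$
\end{Prop}

\begin{proof}
For $x\in G$, let $\phi(x)$ be the proportion of elements $a\in A$ with $ax\in A^2$. Then $\phi$ is a class function, $\phi=1$ on $A$, and $\sum_x\phi(x)=\abs{A^2}$. For $\mathbf y=(y_1,\dots,y_m)\in G^m$, let $\phi_{\mathbf y}(x)$ be the proportion of indices $i$ with $y_ix\in A^2$.

Choose $\mathbf a=(a_1,\dots,a_m)$ uniformly at random from the $m$-tuples of elements of $A$, and fix $x\in G$. The indicators $U_i$ of the events $a_ix\in A^2$ are independent with mean $\phi(x)$. Let $U_1',\dots,U_m'$ be independent copies of them. Khintchine's inequality states that $\Exp\abs{\sum_i\pm c_i}^q\le q^{q/2}(\sum_ic_i^2)^{q/2}$ for real $c_i$, independent random signs and $q\ge2$. Jensen's inequality and the symmetry of each $U_i-U_i'$ therefore give
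\begin{align*}
\Exp\abs{\phi_{\mathbf a}(x)-\phi(x)}^q&\le\Exp\Bigl|\frac1m\sum_i(U_i-U_i')\Bigr|^q\\
&\le\Bigl(\frac qm\Bigr)^{q/2}\Exp\Bigl(\frac1m\sum_i(U_i-U_i')^2\Bigr)^{q/2}\le2\Bigl(\frac qm\Bigr)^{q/2}\phi(x).
\end{align*}
The last step holds because the quantity raised to the power $q/2$ lies in $[0,1]$ and has mean at most $2\phi(x)$. Sum over $x$ and apply Markov's inequality. This shows that at least half of the tuples $\mathbf a$ satisfy
$$\norm{\phi_{\mathbf a}-\phi}_q\le\beta,\quad\text{where }\beta=2(q/m)^{1/2}\abs{A^2}^{1/q}.$$
Call these tuples \emph{good}.

There are at least $\frac12\abs{A}^{m+1}$ pairs $(\mathbf a,s)$ with $\mathbf a$ good and $s\in A$. The tuple $\mathbf as=(a_1s,\dots,a_ms)$ takes at most $\abs{A^2}^m$ values. Hence there are $\mathbf y\in G^m$ and $S\subseteq A$ with $\abs{S}\ge\frac12K^{-m}\abs{A}$ such that $\mathbf ys^{-1}$ is good for every $s\in S$.

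Write $\phi^s$ for the function $x\mapsto\phi(sx)$. Since $\phi_{\mathbf ys^{-1}}(x)=\phi_{\mathbf y}(s^{-1}x)$, we have $\norm{\phi_{\mathbf y}-\phi^s}_q\le\beta$ for all $s\in S$. It follows that $SS^{-1}$ is contained in
$$T=\{t\in AA^{-1}\mid\norm{\phi^t-\phi}_q\le2\beta\}.$$
In particular, $\abs{T}\ge\abs{S}$. Clearly $T=T^{-1}$, and $T$ is normal because $\phi$ is a class function.

Finally, let $u\in T^k$. The triangle inequality gives $\norm{\phi^u-\phi}_q\le2k\beta$. As $\phi=1$ on $A$ and $K^{1/q}\le e$, H\"older's inequality yields
$$1-\frac1{\abs{A}}\sum_{b\in A}\phi(ub)\le2k\beta\abs{A}^{-1/q}\le4ek(q/m)^{1/2}\le\frac1{20}.$$
This is the required inequality.
\end{proof}

\section{The proofs of the theorems and their corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Proposition~\ref{prop:periods} with $k=\lceil90\log(20K)\rceil$, and let $m$ and $T$ be as there. Then $m=O(\log^3 2K)$. Put $L=2K^{m+4}$, so that $K^4\abs{A}\le L\abs{T}$. We show that the normal subgroup $N=N(\mu_T)$ has the required properties.

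As $T\subseteq AA^{-1}$, Lemma~\ref{lem:plunnecke} gives $\abs{T^2}\le L\abs{T}$ and $\abs{AT}\le L\abs{T}$. By Proposition~\ref{prop:chang}, some $B\subseteq T$ with $\abs{B}\ge L^{-9}\abs{T}$ lies in a single coset of $N$. Lemma~\ref{lem:cosets} now yields
$$\abs{AN/N}\le\abs{AT}/\abs{B}\le L^{10}=\exp(O(\log^4 2K)).$$
This proves (i).

Set $H=N'$, $\sigma=\mu_T^{*k}*\mu_A$ and $\nu=\mu_A*\sigma$. Proposition~\ref{prop:periods} gives $\nu(A^2)\ge19/20$. If $\chi\in\Irr(G)$ and $H\not\le\ker\chi$, then Theorem~\ref{thm:main} gives
$$\abs{\widehat\sigma(\chi)}\le\abs{\widehat{\mu_T}(\chi)}^k\le(89/90)^k\le1/(20K).$$
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:smoothing},
$$\abs{\nu(A^2)-(\nu*\mu_H)(A^2)}\le\abs{A^2}^{1/2}\,\frac{\norm{\mu_A}_2}{20K}=\frac{\abs{A^2}^{1/2}}{20K\abs{A}^{1/2}}\le\frac1{20}.$$
Hence $(\nu*\mu_H)(A^2)\ge9/10$. The measure $\nu*\mu_H$ is a convex combination of the uniform measures on the cosets of $H$. Therefore $A^2$ contains at least nine tenths of one of these cosets, and (ii) holds.
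\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:freiman}]
Set $H=N'$ and $n=\abs{AN/N}$. Let $U$ be the intersection of $A^2$ with the coset of $H$ in Theorem~\ref{thm:A}(ii). For each $y\in H$ the sets $U$ and $Uy$ meet, so $H\subseteq A^{-2}A^2$.

Let $B=A^{-1}A\cap N$. Some coset of $N$ contains at least $\abs{A}/n$ elements of $A$, so $\abs{B}\ge\abs{A}/n$. Since $B^2H\subseteq A^{-4}A^4\cap N$, Lemmas~\ref{lem:cosets} and~\ref{lem:plunnecke} give
$$n\abs{B^2H}\le\abs{A^{-4}A^5}\le K^9\abs{A}.$$
Thus $\abs{B^2H}\le K^9\abs{B}\le K^9\abs{BH}$. Apply Theorem~\ref{thm:sanders} to the image of $B=B^{-1}$ in the abelian group $N/H$. We obtain a coset progression of rank $O(\log^6 2K)$ whose preimage $P$ satisfies $P\subseteq B^4H\subseteq(A^{-1}A)^6$ and
$$\abs{P}\ge\exp(-O(\log^7 2K))\abs{BH}\ge\exp(-O(\log^7 2K))\abs{A}/n.$$
The bound on $n$ in Theorem~\ref{thm:A}(i) finishes the proof.
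\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soluble}]
Let $N$ be given by Theorem~\ref{thm:A}. If $N$ is soluble, it lies in the soluble radical and the second alternative holds. Otherwise the last term $R$ of the derived series of $N$ is a non-trivial perfect normal subgroup of $G$ contained in $N'$. The coset in Theorem~\ref{thm:A}(ii) is a union of cosets of $R$, and $A^2$ contains at least nine tenths of one of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
The first assertion restates Theorem~\ref{thm:A}(i). With $H$ and $U$ as in the proof of Corollary~\ref{cor:freiman}, Lemmas~\ref{lem:cosets} and~\ref{lem:plunnecke} give
$$\tfrac9{10}\abs{H}\abs{AH/H}\le\abs{AU}\le\abs{A^3}\le K^3\abs{A}.$$
The cosets of $H$ which meet $A$ are conjugate in $G$, so each contains exactly $\abs{A}/\abs{AH/H}$ elements of $A$. The second assertion follows.
\end{proof}

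We turn to the spectral results.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $\epsilon>0$. For $t\ge0$, consider the normal measure
$$\nu_t=e^{-t}\sum_{n\ge0}\frac{t^n}{n!}\mu^{*n}.$$
It satisfies $\frac{d}{dt}\nu_t=\nu_t*\mu-\nu_t$. Let $C$ be a subgroup not containing $M$, and set $\gamma=\mu(G\setminus C)\ge\epsilon$ and $u(t)=\nu_t(C)$. We have $\mu(y^{-1}C)=1-\gamma$ for $y\in C$, and $\mu(y^{-1}C)\le\gamma$ for $y\notin C$. Hence
$$u'\le(1-\gamma)u+\gamma(1-u)-u=\gamma(1-2u).$$
As $u(0)=1$, it follows that $u(t)\le\frac12+\frac12e^{-2\epsilon t}$.

Now fix $t=1/(8\epsilon)$. Then $u(t)\le\frac12+\frac12e^{-1/4}<9/10$. So every subgroup $C$ with $\nu_t(C)\ge9/10$ contains $M$, which means that $M\le N(\nu_t)$. Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:walk}
\frac1{\chi(1)}\sum_{x\in G}\nu_t(x)\abs{\chi(x)}\le\frac{89}{90}.
\end{equation}

Define $\omega$ and $\theta$ from $\mu$ and $\chi$ as in Section~\ref{sec:jordan}. The class function $f=\mu\overline\omega$ satisfies $\widehat f(\chi)=\theta$, and $\abs{f^{*n}}\le\mu^{*n}$ pointwise. Thus $\sum_x\mu^{*n}(x)\abs{\chi(x)}\ge\theta^n\chi(1)$ for all $n\ge0$. The left-hand side of \eqref{eq:walk} is therefore at least $e^{-t(1-\theta)}\ge1-t(1-\theta)$. We conclude that $1-\theta\ge1/(90t)=8\epsilon/90\ge\epsilon/12$.
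\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
The lower bound is Theorem~\ref{thm:B} with $M=G$ and $\mu=\mu_A$. For the upper bound, choose $C<G$ with $\mu_A(C)=1-\epsilon$. Let $\pi$ be the permutation character of $G$ on the $n\ge2$ cosets of $C$. Every conjugate of $C$ has measure $1-\epsilon$, so $\sum_x\mu_A(x)\pi(x)=n(1-\epsilon)$. On the other hand, $\pi-1$ is a sum of non-principal irreducible characters of total degree $n-1$. Hence $n(1-\epsilon)\le1+(n-1)\lambda$, and so $1-\lambda\le n\epsilon/(n-1)\le2\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generators}]
Write $M=\gen{a_1,\dots,a_r}$ with $a_i\in A$. Let $\mu$ be the distribution of $a_i^x$, where $i\in\{1,\dots,r\}$ and $x\in G$ are chosen independently and uniformly. Then $\mu$ is a normal measure supported on $A$. Suppose that the subgroup $C$ does not contain $M$. For each $x\in G$ the elements $a_1^x,\dots,a_r^x$ generate $M$, so one of them lies outside $C$. Hence $\mu(G\setminus C)\ge1/r$, and Theorem~\ref{thm:B} applies with $\epsilon=1/r$. If $A$ is a conjugacy class, then $\mu=\mu_A$ and we obtain (i).

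For (ii), set $H=M'$. Lemma~\ref{lem:smoothing}, with $\nu$ the point mass at $1$ and $\sigma=\mu^{*n}$, gives
$$\norm{\mu^{*n}-\mu^{*n}*\mu_H}_2\le\Bigl(1-\frac1{12r}\Bigr)^n<\frac1{\abs{M}}.$$
The probability measure $\mu^{*n}*\mu_H$ is supported on $M$ and is constant on each coset of $H$. So it takes a value of at least $1/\abs{M}$ on some coset of $H$. Then $\mu^{*n}$ is positive at every element of this coset, which is therefore contained in $A^n$.
\end{proof}

\end{document}
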